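\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\newcommand\bR{\mathbb{R}}
\newcommand\bT{\mathbb{T}}
\newcommand\bP{\mathbb{P}}
\newcommand\bE{\mathbb{E}}
\newcommand\cM{\mathcal{M}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cL{\mathcal{L}}
\newcommand\cD{\mathcal{D}}
\newcommand\cK{\mathcal{K}}
\newcommand\cS{\mathcal{S}}
\newcommand\cE{\mathcal{E}}
\newcommand\nn[1]{[\![#1]\!]}

\begin{document}

\title{Uniqueness for super-Brownian motion with interactive branching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
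We study super-Brownian motion in $\mathbb{R}^d$ whose branching rate $\gamma(\mu,x)$ depends on the position $x$ and on the present state $\mu$ of the whole population.
The rate is bounded above and away from zero, and it is Lipschitz continuous in $(\mu,x)$, with the Vasershtein metric on measures.
We prove that the martingale problem is well posed in every dimension and for every compactly supported initial measure.
No smallness, differentiability, or special form of the interaction is required.
The result remains true when $\gamma$ is only H\"older continuous in $x$ and Lipschitz continuous in $\mu$ for the dual of a H\"older norm.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns continuous processes $X$, with values in the finite measures on $\bR^d$, such that for every test function $\phi$,
\begin{equation} \label{eq_mp}
\begin{gathered}
M_t(\phi):=X_t(\phi)-X_0(\phi)-\int_0^tX_r(\tfrac12\Delta\phi)\,dr \quad\text{is a martingale},
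\\
\langle M(\phi)\rangle_t=\int_0^tX_r\big(\gamma(X_r,\cdot)\phi^2\big)\,dr.
\end{gathered}
\end{equation}
Here $d\geq1$, $\mu(\phi):=\int\phi\,d\mu$, and $\gamma(\mu,x)$ is a positive function of a measure $\mu$ and a point $x$.

Such a process describes a large population of small individuals that diffuse, split, and die.
An individual at $x$ in a population $\mu$ branches at a rate proportional to $\gamma(\mu,x)$.
If $\gamma$ does not depend on $\mu$, distinct families evolve independently, and the law of $X$ is determined by the log-Laplace equation.
Any dependence on $\mu$ destroys this independence.
Solutions still exist for bounded continuous $\gamma$ (see \cite{MR93}), but their uniqueness is a long-standing problem.
It is discussed in \cite[Chapter V]{P02} and in the introductions of \cite{ABBP02,JXY23}.

We prove uniqueness when $0<\nu\leq\gamma\leq\Lambda$ and
\begin{equation} \label{intro_lip}
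|\gamma(\mu,x)-\gamma(\mu',x')|\leq N\big(d_V(\mu,\mu')+|x-x'|\big),
\end{equation}
where $d_V$ is the Vasershtein (bounded Lipschitz) metric.
The initial measure is assumed to have compact support.
In fact, a local H\"older version of \eqref{intro_lip} is enough; see Assumption \ref{as_lip}.
To our knowledge, uniqueness was not known in general even for $\gamma(\mu,x)=G(x,\mu(\phi))$ with smooth $G$ and $\phi$.

Other kinds of interaction are well understood.
A state-dependent growth rate can be removed by Dawson's Girsanov theorem \cite{D78}.
State-dependent spatial motion was treated under conditions of the type \eqref{intro_lip} by Perkins \cite{P92,P95}, and by Donnelly and Kurtz \cite{DK99}; see also \cite[Chapter V]{P02}.

For interactive branching, the earlier results need additional structure.
The rates in \cite{P95} have to evolve in a prescribed way along ancestral lines, and the rates in \cite{DK99} do not depend on the position.
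Dawson and March \cite{DM95} obtained a perturbation theorem for the related Fleming--Viot operators.
When $\bR^d$ is replaced by a finite set, uniqueness was proved by Athreya, Barlow, Bass, and Perkins \cite{ABBP02}; see also \cite{BP03}, and \cite{BP04} for countable sets.
Ji, Xiong, and Yang \cite{JXY23} treated a one-dimensional model whose rate has a special piecewise form.

When $d=1$, the process has a density which solves a stochastic heat equation, and there is a parallel theory for such equations.
Bass and Perkins \cite{BP12} considered nondegenerate noise coefficients that depend on smooth averages of the solution.
For coefficients that act pointwise, see Mytnik \cite{M98} for powers, Han \cite{H26a,H26b} for nondegenerate H\"older functions, and \cite{C26} for degenerate concave functions.
These results do not apply to \eqref{eq_mp}, where the noise is degenerate and its coefficient is nonlocal.
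For $d\geq2$ there is, moreover, no density to work with.

Our method adapts an idea of Ryu \cite{R26}, who proved $L_p$ estimates for nonlocal operators with Dini continuous kernels.
Freezing such a kernel at a single scale is not enough, so he sorts the jumps by size, uses a spatial grid whose mesh depends on the size, and sums a telescoping series.
A change of the branching rate presents the same difficulty, since it affects families of every size.
We therefore let families play the role of jumps.
It is this scheme that we take from \cite{R26}, not any of its estimates.

The proof goes as follows.
We represent an arbitrary solution $X$ by particles of types $j=0,\dots,J$, where a particle of type $j$ stands for a family of mass about $1/\lambda_j$, and $\lambda_j=A^j\lambda$.
We couple these particles with a second system, whose rates are computed from its own empirical measure $Y$.
Let $\cE$ be the distance between $X$ and $Y$.
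The particles of type $j$ on which the systems disagree have total mass at most of order $C^j\cE$, which cannot be summed.
However, the disagreement is nearly centered and is quickly forgotten.
On a grid of mesh $r_j$, its contribution to $\cE$ is essentially at most
\begin{equation*}
r_j^\beta C^j\cE+r_j^{-d-2}(C^j\cE/\lambda_{j-1})^{1/2}.
\end{equation*}
For a suitable choice of $r_j$ both terms are summable, and we obtain $\cE\leq N/\lambda$.
At this accuracy, the largest families of the two systems can be identified by a change of measure of bounded cost.
It follows that any two solutions have equivalent laws, and an extreme point argument shows that they coincide.

Several other ingredients are borrowed.
The particle system is a discrete form of the level construction of Kurtz and Rodrigues \cite{KR11}, and its lowest type is a backbone in the sense of Evans and O'Connell \cite{EO94}.
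Combining a coupling with a change of measure is the generalized coupling method of Kulik and Scheutzow \cite{KS20}.
The extreme point argument goes back to Jacod and Yor \cite{JY77}.

Section \ref{sec_main} contains the notation and the statements.
Auxiliary facts are gathered in Section \ref{sec_aux}.
The particle systems are constructed and estimated in Section \ref{sec_analysis}, and the theorems are deduced in Section \ref{sec_proof}.

\section{Main results} \label{sec_main}

\subsection{Notation and function spaces}

Let $E$ be either $\bR^d$ or a flat torus $\bT=\bR^d/l\mathbb{Z}^d$ with $l>0$.
The space $\cM(E)$ of finite nonnegative measures on $E$ carries the weak topology.
The total variation norm of a signed measure $m$ is denoted by $|m|$.
For $\alpha\in(0,1]$, set
\begin{equation*}
\|\phi\|_\alpha:=\sup|\phi|+\sup_{x\neq x'}\frac{|\phi(x)-\phi(x')|}{|x-x'|^\alpha},
\qquad
\|m\|_{-\alpha}:=\sup_{\|\phi\|_\alpha\leq1}m(\phi).
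\end{equation*}
Then $\|\phi m\|_{-\alpha}\leq\|\phi\|_\alpha\|m\|_{-\alpha}$.
Each of the norms $\|\cdot\|_{-\alpha}$ metrizes $\cM(E)$, and $d_V(\mu,\mu')=\|\mu-\mu'\|_{-1}$.
We write $B_R$ for the open ball of radius $R$ centered at the origin, and
\begin{equation*}
\cK_R:=\{\mu\in\cM(\bR^d):\mu(1)\leq R,\ \operatorname{supp}\mu\subset\overline{B}_R\}.
\end{equation*}

A \emph{solution} with initial value $\mu_0$ is a probability measure on $C([0,\infty);\cM(E))$ under which the canonical process starts at $\mu_0$ and satisfies \eqref{eq_mp} for all $\phi\in C_b^\infty(E)$.
We often abbreviate $\gamma(\mu,\cdot)$ to $\gamma(\mu)$.

\subsection{Martingale problems with interactive branching rates}

The first assumption is nondegeneracy of the branching.

\begin{assumption} \label{as_bound}
The function $\gamma$ is continuous on $\cM(E)\times E$, and $\nu\leq\gamma\leq\Lambda$ for some constants $0<\nu\leq\Lambda$.
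\end{assumption}

The second one is a weakened form of \eqref{intro_lip}.

\begin{assumption} \label{as_lip}
There is $\alpha\in(0,1]$ with the following property.
For every $R>0$ there is $N_R$ such that, for $\mu,\mu'\in\cK_R$ and $x,x'\in\overline{B}_R$,
\begin{equation*}
|\gamma(\mu,x)-\gamma(\mu',x')|\leq N_R\big(\|\mu-\mu'\|_{-\alpha}+|x-x'|^\alpha\big).
\end{equation*}
\end{assumption}

\begin{theorem} \label{thm_main}
Let $d\geq1$ and $E=\bR^d$, and let Assumptions \ref{as_bound} and \ref{as_lip} hold.
Then for every compactly supported $\mu_0\in\cM(\bR^d)$, problem \eqref{eq_mp} has exactly one solution with initial value $\mu_0$.
\end{theorem}

This is derived from the periodic case.

\begin{theorem} \label{thm_torus}
Let $d\geq1$, $E=\bT$, and $\alpha\in(0,1]$.
Suppose that Assumption \ref{as_bound} holds and that, for all $\mu,\mu'\in\cM(\bT)$ and $x,x'\in\bT$,
\begin{equation} \label{eq_lip}
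|\gamma(\mu,x)-\gamma(\mu',x')|\leq\Lambda\big(\|\mu-\mu'\|_{-\alpha}+|x-x'|^\alpha\big).
\end{equation}
Then for every $\mu_0\in\cM(\bT)$, problem \eqref{eq_mp} has exactly one solution with initial value $\mu_0$.
\end{theorem}

\begin{remark}
$(i)$ Theorem \ref{thm_main} applies to
\begin{equation*}
\gamma(\mu,x)=G\Big(x,\int K(x,y)\,\mu(dy)\Big)
\end{equation*}
whenever $K:\bR^d\times\bR^d\to\bR^n$ is bounded and H\"older continuous, and $G$ is Lipschitz continuous with values in $[\nu,\Lambda]$.

$(ii)$ Existence is known \cite{MR93}, so only uniqueness has to be proved.

$(iii)$ We do not treat interactive spatial motion, rates that vanish, or initial measures with unbounded support in $\bR^d$.
The discontinuous rates of \cite{JXY23} are not covered either.
\end{remark}

\section{Auxiliary results} \label{sec_aux}

Until Section \ref{sec_whole}, we work under the hypotheses of Theorem \ref{thm_torus} and write
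\begin{equation*}
\cM:=\cM(\bT),\qquad\beta:=\alpha/2,\qquad\|m\|:=\|m\|_{-\beta}.
\end{equation*}
Constants $C$ depend only on $d,\alpha,\nu,\Lambda$, and $l$.
Constants $N$ may also depend on $\mu_0$ and on the parameters $A$, $R$, $T$ introduced below.
The phrase ``for large $\lambda$'' refers to a threshold with the same dependence as $N$.
Note that $\|m\|_{-\alpha}\leq C\|m\|$ and $\|\gamma(\mu)\|_\beta\leq C$.

For $r\in(0,1]$, fix a grid $\{x_{r,k}\}_k$ of at most $Cr^{-d}$ points and a smooth partition of unity $\{\chi_{r,k}\}_k$ on $\bT$ with bounded overlap.
We require that $\chi_{r,k}\geq0$ be supported within distance $r$ of $x_{r,k}$, and that $|D^n\chi_{r,k}|\leq Cr^{-n}$ for $n\leq2$.

\begin{lemma}
For every finite signed measure $m$ and $r\in(0,1]$,
\begin{align}
\|m\|&\leq Cr^\beta|m|+\sum_k|m(\chi_{r,k})|, \label{eq_grid1}
\\
\|m\|_{-\alpha}&\leq Cr^\beta\|m\|+\sum_k|m(\chi_{r,k})|. \label{eq_grid2}
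\end{align}
\end{lemma}

\begin{proof}
Let $a\in\{\alpha,\beta\}$ and $\|\phi\|_a\leq1$.
Freeze $\phi$ on the grid by setting $\phi_r:=\sum_k\phi(x_{r,k})\chi_{r,k}$.
Then $|m(\phi_r)|\leq\sum_k|m(\chi_{r,k})|$ and $|\phi-\phi_r|\leq r^a$.
With $a=\beta$ this gives \eqref{eq_grid1}.

Since $\sum_k\nabla\chi_{r,k}=0$, we also have $|\nabla\phi_r|\leq Cr^{a-1}$, and hence $\|\phi-\phi_r\|_a\leq C$.
For $a=\alpha=2\beta$, interpolation yields $\|\phi-\phi_r\|_\beta\leq Cr^\beta$, and \eqref{eq_grid2} follows.
\end{proof}

A random measure $\zeta$ is called a \emph{sample of $\mu$ at intensity $\ell$} if $\ell\zeta$ is a Poisson random measure with mean $\ell\mu$.
The next lemma has to hold for all $\mu'$ at once, because we shall apply it to a measure $\mu'$ that depends on the sample.

\begin{lemma} \label{lem_sample}
There is $\kappa=\kappa(d,\alpha)\in(0,1/8]$ with the following property.
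Let $R\geq1$, $\mu(1)\leq R+1$, and $\ell\geq\lambda$, and let $\zeta$ be a sample of $\mu$ at intensity $\ell$.
For large $\lambda$, with probability at least $1-\exp(-\lambda^{1/2})$ we have
\begin{equation} \label{eq_sample1}
\|\zeta-\mu\|\leq N\ell^{-\kappa}
\end{equation}
and, simultaneously for all $\mu'\in\cM$,
\begin{equation} \label{eq_sample2}
\big\|(\gamma(\mu)-\gamma(\mu'))(\zeta-\mu)\big\|\leq N\ell^{-\kappa}\big(\|\mu-\mu'\|+\lambda^{-1}\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $\varepsilon:=\ell^{-\kappa}$ and
\begin{equation*}
\varrho(\mu'):=\|\mu-\mu'\|+\lambda^{-1},\qquad
\psi_{\mu'}:=\frac{\gamma(\mu)-\gamma(\mu')}{\varrho(\mu')}.
\end{equation*}
Let $\mathcal{H}$ consist of the functions $\phi$ and $\phi\psi_{\mu'}$, where $\|\phi\|_\beta\leq1$ and $\mu'\in\cM$.
By \eqref{eq_lip}, these functions are bounded by $C$.
We have to bound $\sup_{\psi\in\mathcal{H}}|(\zeta-\mu)(\psi)|$ by $N\varepsilon$.

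\textbf{Step 1.}
We show that $\mathcal{H}$ has a $C\varepsilon$-net in the supremum norm with at most $\exp(C\varepsilon^{-c}\log\ell)$ elements, where $c=c(d,\alpha)$.
For the functions $\phi$, it suffices to round their values on the grid of mesh $\varepsilon^{1/\beta}$.
It remains to treat the functions $\psi_{\mu'}$.

If $\varrho(\mu')>1/\varepsilon$, then $|\psi_{\mu'}|\leq C\varepsilon$.
The remaining range $[1/\lambda,1/\varepsilon]$ is covered by $C\varepsilon^{-1}\log\ell$ intervals whose endpoints have ratio $1+\varepsilon$.
The measures $(\mu'-\mu)/\varrho(\mu')$ lie in the unit ball of $\|\cdot\|$.
On this ball $|m(\chi_{r,k})|\leq Cr^{-\beta}$.
Apply \eqref{eq_grid2} with $r=\varepsilon^{1/\beta}$ and round the numbers $m(\chi_{r,k})$ to multiples of $\varepsilon r^d$.
This divides the ball into at most $\exp(C\varepsilon^{-c})$ sets of $\|\cdot\|_{-\alpha}$-diameter at most $C\varepsilon$.

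If $\mu'$ and $\mu''$ correspond to the same interval and the same set, then
$\|\mu'-\mu''\|_{-\alpha}\leq C\varepsilon\varrho(\mu')$.
By \eqref{eq_lip}, $|\psi_{\mu'}-\psi_{\mu''}|\leq C\varepsilon$.
This proves the claim, after increasing $c$.

\textbf{Step 2.}
Take $\kappa:=\min\{1/8,1/(2c)\}$.
For $|\psi|\leq C$, Bernstein's inequality for Poisson integrals gives
\begin{equation*}
\bP\big(|(\zeta-\mu)(\psi)|>\varepsilon\big)\leq2\exp(-\ell\varepsilon^2/N)\leq2\exp(-\ell^{3/4}/N).
\end{equation*}
The net has at most $\exp(C\ell^{1/2}\log\ell)$ elements.
Hence, with the required probability, $|(\zeta-\mu)(\psi)|\leq\varepsilon$ for $\psi=1$ and for every $\psi$ in the net.
On this event $|\zeta-\mu|\leq N$, so the bound extends to $\mathcal{H}$ with $N\varepsilon$ in place of $\varepsilon$.
\end{proof}

The following deterministic estimate expresses the loss of memory.

\begin{lemma} \label{lem_relax}
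Let $s>0$, and let $c_t(x)$ be measurable with $c_t\geq\nu$ and $\|c_t\|_\beta\leq C$.
Let $W_t$, $F_t$, $m_t$ be measurable families of signed measures, locally bounded in total variation and equal to zero for $t<0$.
If
\begin{equation*}
W_t=\int_0^t(F_r-sc_rW_r)\,dr+m_t,\quad t\geq0,
\end{equation*}
then
\begin{equation*}
\|W_t\|\leq C\int_0^\infty e^{-\nu sh/2}\big(\|F_{t-h}\|+s\|m_t-m_{t-h}\|\big)\,dh.
\end{equation*}
\end{lemma}

\begin{proof}
Set $c_t:=\nu$ for $t<0$ and $K_{t,h}:=\exp(-s\int_{t-h}^tc_r\,dr)$.
Solve the linear equation for $W-m$ and use $\int_0^\infty sc_{t-h}K_{t,h}\,dh=1$.
This gives
\begin{equation*}
W_t=\int_0^\infty K_{t,h}\big(F_{t-h}+sc_{t-h}(m_t-m_{t-h})\big)\,dh.
\end{equation*}
It remains to note that $\|K_{t,h}\|_\beta\leq(1+Csh)e^{-\nu sh}\leq Ce^{-\nu sh/2}$.
\end{proof}

We shall use the following case of Kurtz's Markov mapping theorem.
See \cite[Corollary 3.5]{K98} and \cite[Theorem A.15]{KR11}.

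\begin{lemma} \label{lem_kurtz}
Let $\pi:S\to S_0$ be a continuous map of Polish spaces, and let $\Pi$ be a probability kernel from $S_0$ to $S$ with $\Pi(y,\pi^{-1}(y))=1$.
Let $\cD\subset C_b(S)$ be a separating algebra containing $1$.
Let $\cG:\cD\to C_b(S)$ be linear, with $\cG1=0$ and with a graph that is separable in the supremum norm.
Assume that the martingale problem for $\cG$ has a right continuous solution from every point.

Let $X$ be a c\`adl\`ag process in $S_0$ with $X_0=y_0$, such that
\begin{equation*}
\Pi F(X_t)-\int_0^t\Pi\cG F(X_r)\,dr
\end{equation*}
is a martingale for every $F\in\cD$.
Then the martingale problem for $\cG$ with initial law $\Pi(y_0,\cdot)$ has a solution $Z$ with the following properties.
For almost every $t$, the conditional law of $Z_t$ given $\pi(Z_t)$ is $\Pi(\pi(Z_t),\cdot)$.
If $Z$ is taken c\`adl\`ag, then $\pi(Z)$ has the same law as $X$.
\end{lemma}

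Fix $\mu_0\in\cM$ and let $\cS$ be the set of solutions with initial value $\mu_0$.
The last lemma of this section is a form of the Jacod--Yor theorem \cite{JY77}.

\begin{lemma} \label{lem_extreme}
Suppose that, for every $T$, any two elements of $\cS$ have equivalent restrictions to $\sigma(X_t:t\leq T)$.
Then $\cS$ has exactly one element.
\end{lemma}

\begin{proof}
By It\^o's formula, a law with $X_0=\mu_0$ belongs to $\cS$ if and only if
\begin{equation*}
M^f_t:=e^{-X_t(f)}-\int_0^te^{-X_r(f)}X_r\big(-\tfrac12\Delta f+\tfrac12\gamma(X_r)f^2\big)\,dr
\end{equation*}
is a martingale for every smooth $f>0$.
Each $M_t^f$ is a bounded continuous function of the path, so $\cS$ is convex and closed.
The total mass is a martingale with moments bounded uniformly over $\cS$ on bounded time intervals.
Consequently, $\bE|X_t(\phi)-X_r(\phi)|^4\leq N_\phi|t-r|^2$ for $r,t\leq T$, and $\cS$ is tight.
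Being nonempty and compact, $\cS$ has an extreme point $P$.

Consider the span of $1$ and of the variables $1_\Gamma(M^f_t-M^f_r)$, where $r<t$ and $\Gamma\in\sigma(X_v:v\leq r)$.
It is dense in $L_1(P)$.
Otherwise, some nonzero $h$ with $|h|\leq1$ would annihilate it, and $(1\pm h)P$ would be two distinct solutions.
The conditional expectations of an element of this span form a continuous martingale with constant initial value.
By Doob's inequality, the same is true for every element of $L_1(P)$.

Now let $P'\in\cS$, and let $(L_t)_{t\leq T}$ be its density process with respect to $P$.
By the above, we may take $L$ continuous, with $L_0=1$.
Since $LM^f$ is a $P$-martingale, $\langle L,M^f\rangle=0$.
Let $\sigma:=T\wedge\inf\{t:L_t\geq2\}$.
Then $L_{\cdot\wedge\sigma}M^f$ is a martingale, so $L_\sigma P$ and $(2-L_\sigma)P$ belong to $\cS$.
Extremality forces $L_\sigma=1$.
Thus $\sigma=T$ and $L_T=1$.
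As $T$ is arbitrary, $P'=P$.
\end{proof}

\section{Analysis of the particle systems} \label{sec_analysis}

In this section we fix $T>0$ and one solution in $\cS$.
Let $A\geq2$; its value will be chosen in the proof of Proposition \ref{prop_main}.
For large $\lambda$, let $J$ be the least integer with $A^J\geq\lambda^{1/\kappa}$, and put
\begin{equation*}
\lambda_j:=A^j\lambda,\qquad s_j:=\sum_{0\leq i<j}\lambda_i.
\end{equation*}
Then $J\leq N\log\lambda$, $s_0=0$, and $\lambda_{j-1}\leq s_j\leq2\lambda_{j-1}\leq\lambda_j$ for $j\geq1$.

\subsection{Sorting the families by size}

By a \emph{system with rate function} $c_t(x)$ we mean a finite collection of particles of types $0,\dots,J$ that move as independent Brownian motions on $\bT$ and branch as follows.
A particle of type $i$ located at $x$
\begin{itemize}
\item gives birth at $x$ to a particle of type $j$ at rate $\lambda_jc_t(x)$, for each $j>i$;
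\item gives birth at $x$ to a particle of type $i$ at rate $\frac12\lambda_ic_t(x)$;
\item dies at rate $(s_i+\frac12\lambda_i)c_t(x)$.
\end{itemize}
The rate function may be random.
The Brownian property and the rates refer to the underlying filtration.
An \emph{event of type $j$} is the birth or the death of a particle of type $j$.

For such a system, let $\lambda_j\zeta^j_t$ be the counting measure of the particles of type $j$, and set
\begin{equation*}
\bar\zeta^j:=\sum_{0\leq i<j}\frac{\lambda_i}{s_j}\zeta^i\quad(1\leq j\leq J+1),
\qquad
V^j:=\zeta^j-\bar\zeta^j\quad(1\leq j\leq J).
\end{equation*}
The rates show that the branching contributes the drift $-s_jc_tV^j$ to $\zeta^j$ for $j\geq1$, and no drift to $\zeta^0$.
Moreover, we have the telescoping identity
\begin{equation} \label{eq_tele}
\bar\zeta^{J+1}=\zeta^0+\sum_{j=1}^J\frac{\lambda_j}{s_{j+1}}V^j.
\end{equation}

\begin{lemma} \label{lem_lift}
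There is a filtered probability space $(\Omega,(\cF_t),\bP)$ that carries an adapted process $X$, whose law is the given solution, and a system with rate function $\gamma(X_t)$ such that the following holds.
For $t=0$ and for almost every $t$, conditionally on $X_t$, the measures $\zeta^0_t,\dots,\zeta^J_t$ are independent samples of $X_t$ at intensities $\lambda_0,\dots,\lambda_J$.
\end{lemma}

\begin{proof}
\textbf{Step 1.}
We record the particles as a finite list $\mathbf z=((x_1,j_1),\dots,(x_n,j_n))$, in which a newborn is inserted at a uniformly chosen place.
Let $\mathcal{B}_\mu$ be the generator of the list for the rate function $\gamma(\mu)$.
The space $S$ of pairs $(\mu,\mathbf z)$ is locally compact and Polish.

Let $\cD$ be the span of $1$ and of the functions
\begin{equation*}
e^{-\mu(f)}1_{\{n=m\}}\prod_{k=1}^mh_k(x_k,j_k),
\end{equation*}
where $m\geq0$, the functions $f$ and $h_k$ are smooth, and $f>0$.
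This is a separating algebra.
Write $F'(x)$ and $F''(x)$ for the first and second derivatives of $F$ in $\mu$ in the direction $\delta_x$, and define
\begin{align*}
\cL F&:=\mu\big(\tfrac12\Delta F'+\tfrac12\gamma(\mu)F''\big),
\\
\cG F&:=\cL F+\sum_{k=1}^n\gamma(\mu,x_k)F'(x_k)-s_{J+1}\,\mu\big(\gamma(\mu)F'\big)+\mathcal{B}_\mu F.
\end{align*}

The operator $\cG$ maps $\cD$ into $C_0(S)$, so its graph is separable.
At a maximum point of $F$, we have $F'\leq0$ on $\bT$, while $F'=0$ and $F''\leq0$ on $\operatorname{supp}\mu$.
Hence $\cG$ satisfies the positive maximum principle.
Let $\psi$ be a smooth cutoff equal to one near zero, and put $F_\varepsilon:=e^{-\varepsilon\mu(1)}\psi(\varepsilon n)$.
Then $(F_\varepsilon,\cG F_\varepsilon)\to(1,0)$ boundedly and pointwise as $\varepsilon\to0$.
By \cite[Theorems 4.5.4, 4.3.6, and 4.3.8]{EK86}, the martingale problem for $\cG$ has a solution from every point, and every solution has a c\`adl\`ag modification in $S$.

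\textbf{Step 2.}
Let $\Pi(\mu,\cdot)$ be the law of $(\mu,\mathbf z)$, where $\mathbf z$ lists, in uniformly random order, independent Poisson processes of types $j=0,\dots,J$ with means $\lambda_j\mu$.
We claim that
\begin{equation} \label{eq_inter}
\Pi\cG F=\cL\Pi F,\quad F\in\cD.
\end{equation}

First let $F=e^{-\mu(f)}\prod_kh(x_k,j_k)$, without any restriction on $n$.
Put
\begin{equation*}
v_j:=1-h(\cdot,j),\qquad v:=\sum_j\lambda_jv_j,\qquad\gamma:=\gamma(\mu).
\end{equation*}
Then $\Pi F=e^{-\mu(f+v)}$.
By the Mecke formula, $\Pi\mathcal{B}_\mu F=e^{-\mu(f+v)}\mu(\Psi)$, where
\begin{equation*}
\Psi=\sum_i\lambda_i\Big(-\tfrac12\Delta v_i+\gamma\Big[\tfrac12\lambda_iv_i^2+s_iv_i-(1-v_i)\sum_{j>i}\lambda_jv_j\Big]\Big)
=-\tfrac12\Delta v+\tfrac12\gamma v^2.
\end{equation*}
The other terms of $\cG$ contribute $e^{-\mu(f+v)}$ times the $\mu$-integral of
\begin{equation*}
-\tfrac12\Delta f+\tfrac12\gamma f^2-\gamma f\sum_j\lambda_j(1-v_j)+s_{J+1}\gamma f
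=-\tfrac12\Delta f+\tfrac12\gamma f^2+\gamma fv.
\end{equation*}
The two integrands add up to $-\frac12\Delta(f+v)+\frac12\gamma(f+v)^2$.
This is \eqref{eq_inter} for the present $F$.

Now replace $h$ by $zh$, compare the coefficients of $z^m$, and polarize.
This proves \eqref{eq_inter} for those $F\in\cD$ that are symmetric in the list.
The general case follows, because symmetrization commutes with $\cG$ and does not change $\Pi F$.

\textbf{Step 3.}
Each $\Pi F$ is a finite sum of exponentials times polynomials in finitely many variables $\mu(\phi)$.
By It\^o's formula and \eqref{eq_inter}, the given solution satisfies the hypothesis of Lemma \ref{lem_kurtz}.
We obtain a c\`adl\`ag solution $(X,\mathbf z)$ for $\cG$ with the stated marginal and conditional laws.
Letting $f\downarrow0$, we see that $H(\mathbf z_t)-\int_0^t\mathcal{B}_{X_r}H(\mathbf z_r)\,dr$ is a martingale for the test functions $H$ of the list.
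This identifies the compensator of the events.
By L\'evy's theorem, it also shows that the particles move as independent Brownian motions between events.
\end{proof}

The process $X$ need not satisfy \eqref{eq_mp} in the larger filtration $(\cF_t)$.
In what follows we use only its law and the properties stated in Lemma \ref{lem_lift}.

\subsection{Coupling with an autonomous system}

We next construct a second system, which starts as a copy of the first.
Its measures are denoted by $\xi^j$ and $\bar\xi^j$, and we put
\begin{equation*}
Y:=\bar\xi^{J+1},\qquad g_t:=\gamma(X_t)-\gamma(Y_t),\qquad b_t:=\sup_x|g_t(x)|\leq C\|X_t-Y_t\|.
\end{equation*}
At any time, a particle is either \emph{single} or \emph{paired} with a particle of the other system that has the same type and position.
Initially all particles are paired.
The rules are as follows.
\begin{itemize}
\item[(a)] Paired particles move together.
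Every event of type $0$ in the first system is copied by the second, so that $\xi^0=\zeta^0$.
\item[(b)] Consider an event of type $j\geq1$ that a paired particle at $x$ undergoes at rate $ac_t(x)$ when the rate function is $c$.
It happens to both partners at rate $a\min\{\gamma(X_t,x),\gamma(Y_t,x)\}$.
At rate $a|g_t(x)|$, it happens only to the partner with the larger value of $\gamma$.
A joint birth creates a pair, and a one-sided birth creates a single particle.
A one-sided death leaves the survivor single.
\item[(c)] Single particles move independently and have single offspring.
They use the rate function $\gamma(X_t)$ in the first system and $\gamma(Y_t)$ in the second.
\end{itemize}
We realize these rules on an extension of the probability space, by thinning the events of the first system and adding independent Poisson clocks and Brownian motions.
This leaves $X$ and the first system unchanged.
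The total number of particles is dominated by a Yule process.
Thus there is no explosion, and the compensated counting processes used below are square integrable martingales.

The second system would be autonomous if its events of type $0$ used $\gamma(Y)$ instead of $\gamma(X)$.
We arrange this by a change of measure, whose cost is measured by
\begin{equation*}
I_t:=\lambda^2\int_0^tb_r^2\,\zeta_r^0(1)\,dr.
\end{equation*}

\begin{lemma} \label{lem_change}
There is a probability measure $\widetilde\bP$, equivalent to $\bP$ on $\cF_T$, under which the events of type $0$ use the rate function $\gamma(Y_t)$ on $[0,T]$, while the initial law, the motions, and all other rates are unchanged.
It has the following properties.

$(i)$ The law $Q^\lambda$ of $(Y_t)_{t\leq T}$ under $\widetilde\bP$ does not depend on the solution chosen in $\cS$.

$(ii)$ Let $L$ be the density process of $\widetilde\bP$ with respect to $\bP$.
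If $\sigma\leq T$ is a stopping time with $I_\sigma\leq K$, then
\begin{equation*}
\bE L_\sigma^2\leq e^{K/\nu},\qquad\widetilde\bE L_\sigma^{-2}\leq e^{K/\nu}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $L$ be the stochastic exponential that multiplies the rate of each event of type $0$ at $x$ by $\gamma(Y_{t-},x)/\gamma(X_t,x)$.
This ratio lies in $[\nu/\Lambda,\Lambda/\nu]$, and neither set of rates leads to explosion.
Hence $L$ is a positive martingale, and Girsanov's theorem for point processes gives $\widetilde\bP$.

Under $\widetilde\bP$, the second system has rate function $\gamma(Y_t)$, which is a function of its own present configuration.
Its initial law depends only on $\mu_0$, $A$, and $\lambda$.
The law of such a system is determined successively from one event to the next; see \cite[Section 4.10]{EK86}.
This proves $(i)$.

Finally, $L_t^2$ is the product of a nonnegative local martingale starting at $1$ and of
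\begin{equation*}
\exp\Big(\lambda^2\int_0^t\zeta^0_r\big(g_r^2/\gamma(X_r)\big)\,dr\Big)\leq e^{I_t/\nu}.
\end{equation*}
This gives the first bound in $(ii)$.
The second follows by exchanging the two sets of rates.
\end{proof}

\subsection{Estimates for the coupling}

Fix $R\geq1$ and let
\begin{equation*}
\tau:=T\wedge\inf\{t:\zeta^0_t(1)>R\text{ or }I_t\geq\log\lambda\}.
\end{equation*}
Let $\bP^*$ be either $\bP$ or $\widetilde\bP$.
For a real process $Z$ and a signed measure-valued process $W$, set
\begin{equation*}
\nn{Z}:=\Big(\bE^*\int_0^\tau Z_t^2\,dt\Big)^{1/2},\qquad\nn{W}:=\nn{\,\|W\|\,}.
\end{equation*}
All processes are extended by zero to negative times, so that $\nn{Z_{\cdot-h}}\leq\nn{Z}$ for $h\geq0$.
The quantity to be estimated is
\begin{equation*}
\cE:=\nn{X-Y}+\lambda^{-1}.
\end{equation*}
It is finite by the Yule bound, the moment bounds for $X_t(1)$, and Lemma \ref{lem_change}$(ii)$.

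\begin{lemma} \label{lem_source}
For large $\lambda$,
\begin{equation*}
\nn{b\,\zeta^j(1)}\leq N\cE\quad(0\leq j\leq J),\qquad
\nn{gV^j}\leq N\lambda^{-\kappa}\cE\quad(1\leq j\leq J),
\end{equation*}
and $\nn{X-\bar\zeta^{J+1}}\leq N/\lambda$.
\end{lemma}

\begin{proof}
Under $\bP$ and given $X_t$, the measure $\bar\zeta^{J+1}_t$ is a sample of $X_t$ at intensity $s_{J+1}\geq\lambda^{1/\kappa}$.
Let $\Gamma_t$ be the event that $X_t(1)\leq R+1$ and that \eqref{eq_sample1} and \eqref{eq_sample2} hold, with $\mu=X_t$, for each of $\zeta_t^0,\dots,\zeta_t^J$, and $\bar\zeta_t^{J+1}$.

On $\Gamma_t$ we have $\zeta_t^j(1)\leq N$ and $\|X_t-\bar\zeta_t^{J+1}\|\leq N/\lambda$.
Taking $\mu'=Y_t$ in \eqref{eq_sample2}, and recalling that $\bar\zeta^j$ is an average of the $\zeta^i$, we also get
\begin{equation*}
\|g_tV^j_t\|\leq N\lambda^{-\kappa}\big(\|X_t-Y_t\|+\lambda^{-1}\big).
\end{equation*}
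Thus the contribution of $\Gamma_t$ satisfies all three bounds.

If $X_t(1)>R+1$, the conditional probability of $\zeta^0_t(1)\leq R$ is at most $e^{-\lambda/N}$.
Together with Lemma \ref{lem_sample}, this shows that, for almost every $t$,
\begin{equation*}
\bP(\{t<\tau\}\setminus\Gamma_t)\leq(J+3)\exp(-\lambda^{1/2}).
\end{equation*}
Each of the three quantities is always bounded by $CZ_t$, where $Z_t:=X_t(1)+\sum_j\zeta_t^j(1)$.
By Lemma \ref{lem_lift}, $\bE Z_t^8\leq N(J+2)^8$.
By Lemma \ref{lem_change}$(ii)$, $\bE L_\tau^2\leq\lambda^{1/\nu}$.
H\"older's inequality now gives, for either choice of $\bP^*$,
\begin{equation*}
\bE^*\big[1_{\{t<\tau\}\setminus\Gamma_t}Z_t^2\big]
\leq\lambda^{1/(2\nu)}\,\bP(\{t<\tau\}\setminus\Gamma_t)^{1/4}\,(\bE Z_t^8)^{1/4}\leq N\lambda^{-4}.
\end{equation*}
Since $\cE\geq\lambda^{-1}$, this contribution also satisfies the three bounds.
\end{proof}

Let $\lambda_ju_j$ be the number of single particles of type $j$ in the two systems together.
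Then $u_0=0$.
Put
\begin{equation*}
U_j:=\sum_{i\leq j}u_i,\qquad p_j:=b\sum_{i\leq j}\zeta^i(1),\qquad q_j:=U_j+p_j.
\end{equation*}
For $j\geq1$, the number of single particles of type $j$ changes by one at a time, for the following three reasons.
\begin{itemize}
\item A single particle of type $j$ gives birth to type $j$ or dies.
The total rate is at most $2\Lambda\lambda_j^2u_j$, and the resulting drift of $u_j$ is at most $-\nu s_ju_j$.
\item A single particle of a lower type gives birth to type $j$.
The total rate is at most $\Lambda\lambda_js_jU_{j-1}$.
\item A pair undergoes a one-sided event of type $j$.
The total rate is at most $2\lambda_j^2p_j$.
\end{itemize}
These statements hold under both $\bP$ and $\widetilde\bP$.
In particular,
\begin{equation} \label{eq_rate}
\text{the total rate of these changes is at most }C\lambda_j^2q_j.
\end{equation}

\begin{lemma} \label{lem_single}
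There is $C_1=C_1(\nu,\Lambda)\geq2$, independent of $A$, such that for large $\lambda$ and $1\leq j\leq J$,
\begin{equation*}
\nn{q_j}\leq NC_1^j\cE.
\end{equation*}
\end{lemma}

\begin{proof}
Recall that $\lambda_j\leq As_j$ and $s_j\geq\lambda$.
By the list above and \eqref{eq_rate}, the drift of $u_j^2$ is at most
\begin{equation*}
2s_ju_j\big(-\nu u_j+\Lambda U_{j-1}+2Ap_j\big)+Cq_j
\leq s_j\big(-\nu u_j^2+CU_{j-1}^2+CA^2p_j^2+C\lambda^{-2}\big).
\end{equation*}
Here the constants $C$ depend only on $\nu$ and $\Lambda$.
Integrate up to $\tau$, take expectations, and use that $u_j$ starts at zero.
With Lemma \ref{lem_source}, this yields
\begin{equation*}
\nn{u_j}\leq C\nn{U_{j-1}}+N\nn{p_j}+N\lambda^{-1}\leq C\nn{U_{j-1}}+N(j+1)\cE.
\end{equation*}
Since $U_0=0$ and $U_j=U_{j-1}+u_j$, the assertion follows by induction.
\end{proof}

We now sum over the sizes of the families, using a different grid for each size.

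\begin{proposition} \label{prop_main}
One can choose $A$, depending only on $d,\alpha,\nu,\Lambda$, and $l$, so that for every $R\geq1$ and for large $\lambda$,
\begin{equation*}
\cE\leq N/\lambda
\end{equation*}
under both $\bP$ and $\widetilde\bP$.
\end{proposition}

\begin{proof}
\textbf{Step 1.}
We first write the equations for the differences.
For $1\leq j\leq J$, put $D^j:=\zeta^j-\xi^j$ and
\begin{equation*}
W^j:=V^j-(\xi^j-\bar\xi^j)=D^j-\sum_{1\leq i<j}\frac{\lambda_i}{s_j}D^i.
\end{equation*}
Paired particles cancel in $D^j$, so $|D^j|\leq u_j$ and $|W^j|\leq U_j$.
By \eqref{eq_tele} for both systems and Lemma \ref{lem_source},
\begin{equation} \label{eq_sum}
\cE\leq N\lambda^{-1}+\sum_{j=1}^J\nn{W^j}.
\end{equation}

The branching contributes the drift $-s_j(\gamma(Y)W^j+gV^j)$ to $D^j$.
Set $a_{ij}:=\lambda_is_i/s_j^2$ for $1\leq i<j$.
Since $a_{ij}\leq2A^{1-2(j-i)}$, we have
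\begin{equation} \label{eq_aij}
\sum_ia_{ij}\leq4/A,\qquad\sum_ja_{ij}\leq4/A.
\end{equation}
Define
\begin{equation*}
F^j:=-s_jgV^j+s_j\sum_{1\leq i<j}a_{ij}\big(\gamma(Y)W^i+gV^i\big),
\end{equation*}
and define the signed measures $m_t^j$ by
\begin{equation} \label{eq_W}
W^j_t=\int_0^t\big(F^j_r-s_j\gamma(Y_r)W_r^j\big)\,dr+m^j_t.
\end{equation}
The integrand in \eqref{eq_W} is exactly the branching drift of $W^j$.
Therefore, for smooth $\chi$,
\begin{equation} \label{eq_m}
m^j_t(\chi)=\int_0^tW^j_r(\tfrac12\Delta\chi)\,dr+n_t(\chi),
\end{equation}
where $n(\chi)$ is a $\bP^*$-martingale.

Only the motion of the single particles and the changes counted in \eqref{eq_rate} contribute to $n(\chi)$.
The martingale parts of the $D^i(\chi)$ are orthogonal, and $\sum_{i<j}\lambda_i/s_j=1$.
Hence
\begin{equation} \label{eq_bracket}
d\langle n(\chi)\rangle_t\leq C\big(\sup|\chi|^2+\sup|\nabla\chi|^2\big)q_j(t)\,dt.
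\end{equation}

\textbf{Step 2.}
Next we estimate the increments of $m^j$ on a grid of mesh $r\in(0,1]$.
The integrand in \eqref{eq_W} has total variation at most $Cs_jq_j$.
Thus, for $h>0$,
\begin{equation*}
\nn{\,|m^j-m^j_{\cdot-h}|\,}\leq C(1+s_jh)\nn{q_j}.
\end{equation*}
On the other hand, let $\chi=\chi_{r,k}$.
By \eqref{eq_bracket},
\begin{equation*}
\bE^*\int_0^\tau|n_t(\chi)-n_{t-h}(\chi)|^2\,dt\leq h\,\bE^*\langle n(\chi)\rangle_\tau\leq Nr^{-2}h\nn{q_j}.
\end{equation*}
Together with \eqref{eq_m}, this gives
\begin{equation*}
\nn{(m^j-m^j_{\cdot-h})(\chi_{r,k})}\leq Nr^{-2}\big(h\nn{q_j}+h^{1/2}\nn{q_j}^{1/2}\big).
\end{equation*}
There are at most $Cr^{-d}$ indices $k$, so \eqref{eq_grid1} yields
\begin{equation} \label{eq_incr}
\nn{m^j-m^j_{\cdot-h}}\leq Cr^\beta(1+s_jh)\nn{q_j}+Nr^{-d-2}\big(h\nn{q_j}+h^{1/2}\nn{q_j}^{1/2}\big).
\end{equation}

Apply Lemma \ref{lem_relax} to \eqref{eq_W} with $s=s_j$ and $c=\gamma(Y)$.
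Minkowski's inequality, \eqref{eq_incr}, \eqref{eq_aij}, and Lemma \ref{lem_source} then give
\begin{equation} \label{eq_Wj}
\begin{split}
\nn{W^j}\leq{}&C_2\sum_{1\leq i<j}a_{ij}\nn{W^i}+N\lambda^{-\kappa}\cE
\\
&+Cr^\beta\nn{q_j}+Nr^{-d-2}\big(s_j^{-1}\nn{q_j}+s_j^{-1/2}\nn{q_j}^{1/2}\big),
\end{split}
\end{equation}
where $C_2$ does not depend on $A$.

\textbf{Step 3.}
Finally we choose the meshes.
Fix $A\geq2$ so large that
\begin{equation*}
4C_2/A\leq1/2,\qquad C_1A^{-\beta/(4d+8)}\leq1/2.
\end{equation*}
Let $\theta\in(0,1]$, and use \eqref{eq_Wj} with
\begin{equation*}
r=r_j:=\theta A^{-j/(4d+8)}.
\end{equation*}
Then $r_j^{-d-2}=\theta^{-d-2}A^{j/4}$, while $s_j\geq A^{j-1}\lambda$ and $C_1A^{-1/4}\leq1/2$.
By Lemma \ref{lem_single}, the second line of \eqref{eq_Wj} is at most
\begin{equation*}
N2^{-j}\Big(\theta^\beta\cE+\theta^{-d-2}\big(\cE/\lambda+(\cE/\lambda)^{1/2}\big)\Big),
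\end{equation*}
with $N$ independent of $\theta$.

Sum \eqref{eq_Wj} over $j$.
The numbers $\nn{W^i}$ are finite, so \eqref{eq_aij} allows us to absorb the first term on the right.
Using \eqref{eq_sum}, we arrive at
\begin{equation*}
\cE\leq N\lambda^{-1}+N\big(J\lambda^{-\kappa}+\theta^\beta+\theta^{-d-2}\lambda^{-1}\big)\cE+N\theta^{-d-2}(\cE/\lambda)^{1/2}.
\end{equation*}
Choose $\theta$ so that $N\theta^\beta\leq1/4$.
Since $J\leq N\log\lambda$, the coefficient of $\cE$ on the right is at most $1/2$ for large $\lambda$.
Hence $\cE\leq N/\lambda+N(\cE/\lambda)^{1/2}$, which implies $\cE\leq N/\lambda$.
\end{proof}

\section{Proof of the main results} \label{sec_proof}

\subsection{Uniqueness on the torus}

\begin{proof}[Proof of Theorem \ref{thm_torus}]
Fix $T$, and take $A$ from Proposition \ref{prop_main}.
The parameter $R$ enters only the stopping time $\tau$, not the coupling or the measure $Q^\lambda$.
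For c\`adl\`ag paths in $\cM$, put
\begin{equation*}
\rho(\omega,\omega'):=\int_0^T\min\{1,\|\omega_t-\omega'_t\|\}\,dt.
\end{equation*}

\textbf{Step 1.}
Consider the construction of Section \ref{sec_analysis} for a given solution.
We claim that, along any sequence $\lambda\to\infty$ and for any events $\Gamma_\lambda\in\cF_T$,
\begin{equation} \label{eq_contig}
\bP(\Gamma_\lambda)\to0\quad\Longleftrightarrow\quad\widetilde\bP(\Gamma_\lambda)\to0,
\end{equation}
and that
\begin{equation} \label{eq_close}
\rho(X,Y)\to0\quad\text{in $\bP$-probability}.
\end{equation}

By Proposition \ref{prop_main}, $\bE^*I_\tau\leq CR\lambda^2\cE^2\leq N(R)$ for large $\lambda$.
Fix $K>0$, let $\lambda\geq e^K$, and set $\sigma:=\tau\wedge\inf\{t:I_t\geq K\}$.
Under both measures, $\zeta^0(1)$ is a nonnegative martingale with mean $\mu_0(1)$.
Therefore,
\begin{equation*}
\bP^*(\sigma<T)\leq\delta:=\frac{\mu_0(1)}{R}+\frac{N(R)}{K}.
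\end{equation*}
The event $\Gamma_\lambda\cap\{\sigma=T\}$ belongs to $\cF_\sigma$.
By Lemma \ref{lem_change}$(ii)$ and the Cauchy--Schwarz inequality,
\begin{equation*}
\widetilde\bP(\Gamma_\lambda)\leq\delta+e^{K/(2\nu)}\bP(\Gamma_\lambda)^{1/2},
\qquad
\bP(\Gamma_\lambda)\leq\delta+e^{K/(2\nu)}\widetilde\bP(\Gamma_\lambda)^{1/2}.
\end{equation*}
Proposition \ref{prop_main} also gives $\bE\rho(X,Y)\leq T\delta+N(R)/\lambda$.
We can make $\delta$ arbitrarily small by choosing first $R$ and then $K$.
This proves \eqref{eq_contig} and \eqref{eq_close}.

\textbf{Step 2.}
Let $P_1,P_2\in\cS$, restricted to $C([0,T];\cM)$.
Let $H$ be a nonempty compact subset of this space with $P_2(H)=0$.
Denote by $H_n$ the set of c\`adl\`ag paths $\omega$ with $\rho(\omega,H)<1/n$.
By \eqref{eq_close}, we can choose $\lambda(n)\to\infty$ so that, for both solutions,
\begin{equation*}
\bP\big(\rho(X,Y)\geq1/n\big)\leq1/n\quad\text{when }\lambda=\lambda(n).
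\end{equation*}

Since $H$ is also compact for $\rho$, the construction for $P_2$ satisfies
\begin{equation*}
\bP(Y\in H_n)\leq P_2\big(\rho(\cdot,H)<2/n\big)+1/n\to0.
\end{equation*}
By \eqref{eq_contig}, $Q^{\lambda(n)}(H_n)\to0$.
By Lemma \ref{lem_change}$(i)$, the construction for $P_1$ has the same measures $Q^{\lambda(n)}$.
So the other implication in \eqref{eq_contig} gives $\bP(Y\in H_n)\to0$ in that construction as well.
Consequently,
\begin{equation*}
P_1(H)\leq\bP(Y\in H_n)+1/n\to0.
\end{equation*}

By inner regularity, $P_1\ll P_2$, and by symmetry the two laws are equivalent.
As $T$ is arbitrary, Lemma \ref{lem_extreme} shows that $\cS$ consists of one point.
\end{proof}

\subsection{Uniqueness in the whole space} \label{sec_whole}

The passage to $\bR^d$ uses the compact support property.
We obtain it by the barrier argument of Iscoe \cite{I88}.

\begin{lemma} \label{lem_support}
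Let $E=\bR^d$, let Assumption \ref{as_bound} hold, and let $\mu_0$ have compact support.
Put $\tau_R:=\inf\{t:X_t\notin\cK_R\}$.
Then every solution $P$ with initial value $\mu_0$ satisfies $P(\tau_R<\infty)\to0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
The total mass is a nonnegative martingale, so it exceeds $R$ with probability at most $\mu_0(1)/R$.

To control the support, let
\begin{equation*}
w(x):=\frac{9(4d+24)}{\nu}\,\frac{R^2}{(R^2-|x|^2)^2},\quad x\in B_R.
\end{equation*}
A direct computation gives $\Delta w\leq\nu w^2/9$.
Take a smooth, concave, nondecreasing function $\Psi$ that equals the identity on $[0,1]$ and is constant on $[3,\infty)$.
Set $v_n:=n\Psi(w/n)$ in $B_R$, and extend it by the constant $n\Psi(3)\geq n$.
Then $v_n\in C_b^\infty(\bR^d)$.
Wherever $\Psi'(w/n)\neq0$ we have $w\leq3v_n$, and hence $\Delta v_n\leq\nu v_n^2$ on $\bR^d$.

By It\^o's formula, $1-e^{-X_t(v_n)}$ is a nonnegative supermartingale.
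Therefore, if $\operatorname{supp}\mu_0\subset B_{R/2}$,
\begin{equation*}
P\Big(\sup_tX_t(\bR^d\setminus B_R)\geq1/n\Big)\leq\frac{\mu_0(w)}{1-e^{-1}}\leq N(d,\nu)\mu_0(1)R^{-2}.
\end{equation*}
It remains to let $n\to\infty$ and then $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Take $R\geq1$ with $\mu_0\in\cK_R$, and regard $\overline{B}_R$ as a subset of $\bT=\bR^d/8R\mathbb{Z}^d$.
For measures supported in $\overline{B}_R$, the norms $\|\cdot\|_{-\alpha}$ on $\bT$ and on $\bR^d$ are equivalent.
By Assumption \ref{as_lip}, the restriction of $\gamma$ to $\cK_R\times\overline{B}_R$ is thus Lipschitz continuous for the metric $\|\mu-\mu'\|_{-\alpha}+|x-x'|^\alpha$ on $\cM(\bT)\times\bT$.
McShane's extension, followed by truncation to $[\nu,\Lambda]$, produces a function $\gamma_R$ that agrees with $\gamma$ on this set.
It satisfies the hypotheses of Theorem \ref{thm_torus} with a larger $\Lambda$.
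Let $P^R_\mu$ be the unique solution on $\bT$ for $\gamma_R$ with initial value $\mu$.
It is a Borel function of $\mu$ by \cite[Theorem 4.4.6]{EK86}.

Let $P$ be any solution on $\bR^d$ with initial value $\mu_0$.
Up to time $\tau_R$, the process stays in the closed set $\cK_R$ and solves the problem on $\bT$ for $\gamma_R$.
Continue it after $\tau_R$ with the law $P^R_{X_{\tau_R}}$, as in \cite[Section 4.6]{EK86}.
The result is a solution on $\bT$ with initial value $\mu_0$, so its law is $P^R_{\mu_0}$.
It coincides with $X$ on $\{\tau_R=\infty\}$.

Identify $\bT$ with $[-4R,4R)^d$.
For two solutions $P_1,P_2$ and any measurable set $\Gamma$ of paths, we conclude that
\begin{equation*}
|P_1(\Gamma)-P_2(\Gamma)|\leq P_1(\tau_R<\infty)+P_2(\tau_R<\infty).
\end{equation*}
By Lemma \ref{lem_support}, the right-hand side tends to zero as $R\to\infty$.
Hence $P_1=P_2$.
\end{proof}

\end{document}
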